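\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bir}{{\rm Bir}(\mathbb{P}^{2})}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\proof}{\noindent{\it Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\newtheorem{main}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{cor}{Corollary}
\newtheorem{exam}{Example}
\newtheorem{defi}{Definition}

\title{Del Pezzo surfaces, the $E_8$ lattice and the Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the plane Cremona group of an algebraically closed field acts without fixed point on a ${\rm CAT}(0)$ piecewise Euclidean complex of dimension $8$, whose maximal cells are Voronoi cells of the $E_8$ lattice. A subgroup fixes a point exactly when it has bounded degree or preserves a pencil of rational curves. No contractible complex of smaller dimension has such stabilizers. We also show that the degree is a convex function on this complex and that its nef points form a convex subset, and we obtain a Helly theorem for subgroups of the Cremona group.
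\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Cremona group and nonpositive curvature}

We work over an algebraically closed field ${\bf k}$ of any characteristic, and write $\bir$ for the group of birational self-maps of the plane.

Much of what is known about this group comes from two actions on ${\rm CAT}(0)$ spaces. Cantat~\cite{cantat} made it act on a hyperbolic space built from the Picard--Manin lattice. This is the action through which Delzant and Py~\cite{dp} studied homomorphisms from K\"ahler groups to $\bir$. Later, Lonjou and Urech~\cite{lu} made it act on ${\rm CAT}(0)$ cube complexes. These spaces are infinite dimensional.

The finite dimensional picture has been less satisfactory. Cornulier~\cite{cornulier} proved that $\bir$ fixes a point whenever it acts on a complete real tree. Wright~\cite{wright} and Lamy and Zimmermann~\cite{lz} built simply connected $2$-complexes which encode generators and relations. But the first is not Gromov hyperbolic~\cite{lonjou2}, and the second is not ${\rm CAT}(0)$. He~\cite{he} built a contractible complex out of Mori fibre spaces, with cells of unbounded dimension. Our purpose is to show that the Cremona group does have a finite dimensional geometry of nonpositive curvature.

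\begin{defi}
A subgroup of $\bir$ is {\rm bounded} if the degrees of its elements are bounded. The {\rm Jonqui\`eres group} $J$ is the stabilizer of a pencil of lines. A subgroup is {\rm of Mori type} if it is bounded or conjugate to a subgroup of $J$.
\end{defi}

\begin{main}\label{complex}
There is a complete ${\rm CAT}(0)$ piecewise Euclidean complex $\DD$ of dimension $8$, with a faithful action of $\bir$ by cellular isometries, such that:
\begin{enumerate}
\item Every cell is a face of an $8$-cell. Every $8$-cell is isometric to the Voronoi cell of the lattice $E_8$, and lies in an isometrically embedded $\R^8$ tiled by such cells.
\item A subgroup of $\bir$ fixes a point of $\DD$ if and only if it is of Mori type. In particular $\bir$ fixes no point.
\item An element which fixes no point translates a geodesic line. The translation lengths form a discrete subset of $[0,\infty)$.
\end{enumerate}
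\end{main}

Three comments are in order. First, the construction is explicit. The vertices of $\DD$ are the classes $\ell'/3$ and $f'/2$ of the Picard--Manin space, where $\ell'$ and $f'$ run over the orbits, under the Weyl group, of the class of a line and of the class of a pencil of lines. These two kinds of vertices are the shallow holes and the deep holes of $E_8$. The cells are faces of the convex hull of the vertices, and the metric is minus the intersection form.

Second, the action differs from the one on the hyperbolic space. There, both Jonqui\`eres twists and Halphen twists are parabolic. On $\DD$ the former are elliptic, and the latter have an axis.

Third, the dimension cannot be lowered. Recall from~\cite{farb} that a group has property ${\rm FA}_n$ if each of its actions by cellular isometries on an $n$-dimensional ${\rm CAT}(0)$ polyhedral complex with finitely many shapes of cells has a fixed point.

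\begin{cor}\label{optimal}
The group $\bir$ does not have property ${\rm FA}_8$. If it acts cellularly on a contractible CW complex with all cell stabilizers of Mori type, then this complex has dimension at least $8$.
\end{cor}

To our knowledge, no fixed point free action of $\bir$ on a finite dimensional ${\rm CAT}(0)$ complex was previously known over an algebraically closed field. We do not decide whether $\bir$ has ${\rm FA}_n$ for $2\le n\le 7$.

\subsection{Convexity and fixed points}

A point $x$ of $\DD$ is a real divisor class on some blow-up of $\PP^2$. It therefore has a degree $x\cdot\ell$, where $\ell$ is the class of a line, and one can ask whether it is nef. We write $\|v\|^2=-v\cdot v$, and $d$ for the distance of $\DD$. A {\it model} is a smooth projective surface with a birational map to $\PP^2$.

\begin{main}\label{convex}
\begin{enumerate}
\item For $x,y\in\DD$ one has $d(x,y)\le\|x-y\|$.
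\item Let $a$ be a class with $a^2\ge0$ and $a\cdot\ell\ge0$. Then $x\mapsto a\cdot x$ is convex along the geodesics of $\DD$. In particular the degree is convex.
\item The set $\NN$ of nef points of $\DD$ is closed and convex. It is the union, over all models $Y$ with $K_Y^2>0$, of the sets
$$\{x\in\Pic(Y)\otimes\R\ :\ x\mbox{ is nef},\ -K_Y\cdot x=1\}.$$
\end{enumerate}
\end{main}

Thus the nef polytopes of the models with $K_Y^2>0$ fit together into a complete ${\rm CAT}(0)$ space. Those of the del Pezzo surfaces of degree $1$ are whole $8$-cells.

Finite dimensionality yields a local-to-global principle, by the method of Farb~\cite{farb}.

\begin{cor}\label{helly}
Let $G_1,\ldots,G_m$ be subgroups of $\bir$. If any nine or fewer of them generate a group of Mori type, then together they generate a group of Mori type.
\end{cor}

\proof Take a counterexample with $m$ minimal, so that $m\ge10$. The fixed sets of the $G_i$ are convex subcomplexes of the barycentric subdivision of $\DD$. Any $m-1$ of them meet, but not all $m$. By the nerve theorem their union $U$ has the homotopy type of the sphere $S^{m-2}$. Since $\DD$ is contractible and $m-1>8$, we get $H_{m-2}(U)=H_{m-1}(\DD,U)=0$, a contradiction.\qed

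\begin{cor}\label{degree}
If $\tau(g)$ is the translation length of $g\in\bir$ on $\DD$, then for all $n$
$$\deg(g^n)\ \ge\ 1+\tfrac92\,\tau(g)^2n^2 .$$
Equality holds for the translations of a general pencil of cubics.
\end{cor}

\begin{rem}{\rm
If $S$ is a geometrically rational surface over any field, then ${\rm Bir}(S)$ embeds in the Cremona group of the algebraic closure. So it also acts on a complex as in Theorem~\ref{complex}.}
\end{rem}

\subsection{About the proofs}

The argument has two independent halves.

The first is Lorentzian. The spacelike faces of the convex hull of a discrete subset of Minkowski space form a nonpositively curved complex. This convex hull goes back to Epstein and Penner~\cite{ep}. Its curvature was determined, for hyperbolic manifolds, by Charney, Davis and Moussong~\cite{cdm}; see also~\cite{doz}. Our sets contain both timelike and isotropic vectors, and our complexes are not locally finite, so we give a full proof. It uses parallel hypersurfaces, which are the levels of the cosmological time studied in~\cite{bonsante,mess}.

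The second half is the choice of the discrete set. Following Blanc and Cantat~\cite{bc}, we place $\bir$ inside an infinite Weyl group. The closest earlier work is Lonjou's Voronoi tessellation~\cite{lonjou1} for the orbit of $\ell$. She showed that adjacent cells differ either by a Jonqui\`eres map or by a map with at most eight base points. Jonqui\`eres maps have arbitrarily many base points, and this makes the dual complex infinite dimensional. Our main observation is that adding the isotropic classes of pencils, normalized like $\ell$ by their anticanonical degree, replaces each Jonqui\`eres family by a single vertex. The faces that remain have dimension at most $8$.

Section~\ref{hulls} treats convex hulls, and section~\ref{construction} builds $\DD$. Nef classes are studied in section~\ref{nef}. The last section identifies the stabilizers and completes the proofs.

\section{Convex hulls in Minkowski space}\label{hulls}

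\subsection{The complex of spacelike faces}

Let $V$ be a real vector space with a form of signature $(1,n)$, and put $\|v\|^2=-v\cdot v$. Let $C$ be a component of $\{c^2>0\}$. For $c\in C$ put $|c|=\sqrt{c^2}$, and let $H=\{c\in C:|c|=1\}$ be the hyperbolic space. Recall that $c\cdot c'\ge|c||c'|$ on $C$, and that $\|\cdot\|$ is a Euclidean norm on $c^\perp$ for $c\in C$.

We fix a nonempty set $S\subset V$ with the following property.
\begin{itemize}
\item[(F)] For every compact $K\subset C$ and every $R$, only finitely many $s\in S$ satisfy $c\cdot s\le R$ for some $c\in K$.
\end{itemize}
For $c\in C$ define
$$\mu(c)=\min_{s\in S}c\cdot s,\qquad F(c)={\rm conv}\{s\in S:\ c\cdot s=\mu(c)\},\qquad D=\bigcup_{c\in C}F(c).$$
By (F), near each $c$ the concave function $\mu$ is the minimum of finitely many linear forms. This has three consequences. The polytope $F(c')$ is a face of $F(c)$ when $c'$ is near $c$. Every face of $F(c)$ is of the form $F(c+\varepsilon v)$. The derivative of $\mu$ at $c$ in the direction $v$ is $\min_{x\in F(c)}v\cdot x$.

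On the convex hull of $S$ we have $c\cdot x\ge\mu(c)$, with equality exactly on $F(c)$. So $F(c)\cap F(c')$ is empty or a face of both. Hence $D$ is a polyhedral complex. The cell $F(c)$ is parallel to $c^\perp$, so $\|\cdot\|$ makes it a Euclidean polytope. Let $d(x,x')$ be the infimum of the lengths of the polygonal paths from $x$ to $x'$ each of whose segments lies in a cell.

\begin{prop}\label{hull}
For distinct $x,x'\in D$ one has $\|x-x'\|^2>0$ and $d(x,x')\le\|x-x'\|$. For all $x_1,\ldots,x_4\in D$, the numbers $d_{ij}=d(x_i,x_j)$ satisfy
\begin{equation}\label{quad}
d_{13}^2+d_{24}^2\ \le\ d_{12}^2+d_{23}^2+d_{34}^2+d_{41}^2 .
\end{equation}
\end{prop}

We shall use the theorem of Berg and Nikolaev~\cite{bn}: a geodesic metric space is ${\rm CAT}(0)$ if and only if all its quadruples satisfy~(\ref{quad}).

\begin{lemma}\label{elementary}
Let $t\ge0$ and $c,c'\in H$.
\begin{enumerate}
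\item Suppose that $z\in V$ satisfies $b\cdot z\ge\mu(b)+t|b|$ for all $b\in C$, with equality for $b=c$. Then $z-tc\in F(c)$.
\item Let $x\in F(c)$, $x'\in F(c')$, $z=x+tc$ and $z'=x'+tc'$. Then $\|x-x'\|^2>0$ unless $x=x'$, and
\begin{equation}\label{mono}
\|z-z'\|^2\ \ge\ \|x-x'\|^2+t^2\,{\rm dist}_H(c,c')^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\proof Differentiating the hypothesis of (1) at $c$ gives $v\cdot(z-tc)\ge\min_{x\in F(c)}v\cdot x$ for every $v\in V$. So no linear form separates $z-tc$ from $F(c)$.

For (2), note that $c\cdot(x-x')\le0\le c'\cdot(x-x')$. Hence $x-x'$ is orthogonal to a point of the segment $[c,c']$, which gives the first claim. The same inequalities show that the cross term $-2t(c-c')\cdot(x-x')$ of $\|z-z'\|^2$ is nonnegative. Finally $\|c-c'\|^2=2\cosh{\rm dist}_H(c,c')-2\ge{\rm dist}_H(c,c')^2$.\qed

\subsection{Parallel hypersurfaces}

For $t>0$ let
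$$M_t=\{x+tc\ :\ c\in H,\ x\in F(c)\}.$$
By~(\ref{mono}), a point $z\in M_t$ determines $x$ and $c$, and they depend continuously on $z$. Choose orthonormal coordinates $V=\R\times\R^n$ with $(1,0)\in C$. We write $\langle\, ,\rangle$ and $|\cdot|_0$ for the usual scalar product and norm of $\R^n$.

\begin{lemma}\label{graph}
The set $M_t$ is the graph of a convex function $\varphi:\R^n\to\R$ of class $C^1$, with $|\nabla\varphi|_0<1$.
\end{lemma}

\proof For $\eta\in\R^n$ and $|p|_0<1$ put $q(p)=\langle p,\eta\rangle+\mu(1,p)$, and
$$\varphi(\eta)=\sup_{|p|_0<1}\Big(q(p)+t\sqrt{1-|p|_0^2}\Big).$$
The function $q$ is concave and bounded above, so $\varphi$ is finite. It is convex in $\eta$. A point $z=(z_0,\eta)$ satisfies $z_0\ge\varphi(\eta)$ if and only if $b\cdot z\ge\mu(b)+t|b|$ for all $b\in C$. For $z=x+tc\in M_t$ these inequalities hold, with equality at $b=c$. So $M_t$ lies in the graph of $\varphi$.

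The supremum is attained. Otherwise there is a maximizing sequence $p_i$ with $|p_i|_0\to1$, and then $q(p_i)\to\varphi(\eta)$. Evaluating at $\lambda p_i$, for $0<\lambda<1$, and using the concavity of $q$, we obtain in the limit
$$\varphi(\eta)\ \ge\ \lambda\varphi(\eta)+(1-\lambda)q(0)+t\sqrt{1-\lambda^2}.$$
This is false for $\lambda$ near $1$.

Let $p$ be a maximizer, and let $c\in H$ be proportional to $(1,p)$. By Lemma~\ref{elementary}(1), $(\varphi(\eta),\eta)\in F(c)+tc$. So the graph is $M_t$. Moreover $p$ is a subgradient of $\varphi$ at $\eta$, and it depends continuously on $\eta$ because $c$ does. Hence $\varphi$ is $C^1$ and $\nabla\varphi(\eta)=p$.\qed

The form $\|\cdot\|^2$ thus induces on $M_t\simeq\R^n$ the continuous Riemannian metric $g=|d\eta|_0^2-d\varphi^2$. Let $d_t$ be its distance.

\begin{lemma}\label{limit}
Let $c,c'\in H$, $x\in F(c)$ and $x'\in F(c')$. Then $d(x,x')\le d_t(x+tc,x'+tc')$, and the right-hand side tends to $d(x,x')$ as $t\to0$. Subsets of $M_t$ which are bounded for $d_t$ are bounded in $V$.
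\end{lemma}

\proof Let $z(s)=x(s)+tc(s)$ be a $C^1$ path in $M_t$. For $s'$ near $s$, the point $x(s')$ lies in $F(c(s))$. By~(\ref{mono}),
$$d(x(s),x(s'))\le\|x(s)-x(s')\|\le\|z(s)-z(s')\|=|s-s'|\,\|\dot z(s)\|+o(|s-s'|).$$
This holds at every $s$, and integration gives the first inequality. In the same way $t\,{\rm dist}_H(c,c')\le d_t(x+tc,x'+tc')$. So on a $d_t$-bounded set $c$ stays in a compact subset of $H$. By (F), $x$ then stays in finitely many cells. This proves the last assertion.

Now take a polygonal path of length $L$ from $x$ to $x'$, with segments in $F(c_1),\ldots,F(c_r)$, where $c_i\in H$. Put $c_0=c$ and $c_{r+1}=c'$. Translate the $i$-th segment by $tc_i$, so that it lies in $M_t$. A point $y\in F(c_i)\cap F(c_{i+1})$ lies in $F(b)$ for every $b$ on the hyperbolic segment $[c_i,c_{i+1}]$. So the arcs $y+t[c_i,c_{i+1}]$ lie in $M_t$, and they join the translated segments. The resulting path has length $L+t\sum_i{\rm dist}_H(c_i,c_{i+1})$. This gives the limit.\qed

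\noindent{\it Proof of Proposition~\ref{hull}.} Let $x\neq x'$, and put $z=x+tc$, $z'=x'+tc'$ as above. By Lemma~\ref{elementary}, $\|x-x'\|^2>0$ and $\|z-z'\|^2>0$. Choose the coordinates so that $z$ and $z'$ have the same first coordinate. Since $g\le|d\eta|_0^2$, the path of $M_t$ above the segment $[z,z']$ has length at most $\|z-z'\|$. Letting $t\to0$ gives $d(x,x')\le\|x-x'\|$.

By Lemma~\ref{limit}, it remains to prove~(\ref{quad}) for four points $\eta_1,\ldots,\eta_4$ of $(\R^n,d_t)$. Let $R$ exceed their mutual distances. Choose a compact Euclidean ball $U$ containing the $d_t$-ball of radius $3R$ about $\eta_1$, and a larger concentric ball $U'$. Put $\lambda=\max_{U'}|\nabla\varphi|_0<1$. The supremum of the affine functions tangent to $\varphi$ at the points of $U'$ is convex and $\lambda$-Lipschitz, and it equals $\varphi$ on $U'$. Convolution with a smooth approximate identity turns it into smooth, convex, $\lambda$-Lipschitz functions $\psi_\varepsilon$, with $\nabla\psi_\varepsilon\to\nabla\varphi$ uniformly on $U$.

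The metric $g_\varepsilon=|d\eta|_0^2-d\psi_\varepsilon^2$ is complete, since $g_\varepsilon\ge(1-\lambda^2)|d\eta|_0^2$. Let $u,v$ be orthonormal for $g_\varepsilon$, and let $Q$ be the Hessian of $\psi_\varepsilon$. By the Gauss equation in Minkowski space, the sectional curvature of the plane they span is
$$-\frac{Q(u,u)Q(v,v)-Q(u,v)^2}{1-|\nabla\psi_\varepsilon|_0^2}\ \le\ 0 .$$
So $(\R^n,g_\varepsilon)$ is ${\rm CAT}(0)$ and satisfies~(\ref{quad}).

On $U$ the ratio $g_\varepsilon/g$ tends uniformly to $1$. A path starting at some $\eta_i$ needs $g$-length at least $2R$ to leave $U$. Hence the $g_\varepsilon$-distances between the $\eta_i$ converge to their $d_t$-distances, and~(\ref{quad}) passes to the limit.\qed

\section{Construction of the complex}\label{construction}

\subsection{The Picard--Manin lattice and its Weyl group}

We refer to~\cite{cantat} and~\cite[\S5.1]{dp} for the following facts. The Picard--Manin lattice $Z$ is the direct limit of the groups $\Pic(Y)$ over all models $Y$. It carries the intersection form, and $\bir$ acts on it faithfully by isometries. Let $B(Y)$ be the set of proper and infinitely near points of $Y$. There is an orthogonal decomposition
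$$Z=\Pic(Y)\oplus\bigoplus_{q\in B(Y)}\Z e_q,\qquad e_q^2=-1 .$$
We put $B=B(\PP^2)$, so that $Z$ has the basis $\ell,(e_p)_{p\in B}$. We work in $Z\otimes\R$, {\it without completing it}. The cone $C$ is defined by $c^2>0$ and $c\cdot\ell>0$, and $\overline C$ by the corresponding weak inequalities. The anticanonical degree is the linear form $\kappa$ with $\kappa(\ell)=3$ and $\kappa(e_p)=1$. On $\Pic(Y)$ it is intersection with $-K_Y$.

Let $I\subset B$ be a finite set with at least nine elements, numbered $1,\ldots,n$. Let $V_I$ be the span of $\ell,e_1,\ldots,e_n$. For $j\le n$ let $V_j$ be the span of $\ell,e_1,\ldots,e_j$, and put
$$k_j=3\ell-e_1-\cdots-e_j,\qquad f_i=\ell-e_i .$$
On $V_j$ we have $\kappa(x)=k_j\cdot x$. The simple roots are
$$\alpha_0=\ell-e_1-e_2-e_3,\qquad\alpha_i=e_i-e_{i+1}\quad(1\le i<n).$$
The reflections $r_i(x)=x+(x\cdot\alpha_i)\alpha_i$ generate a Coxeter group $W_I$, which does not depend on the numbering. It preserves $Z$, $\kappa$ and $C$. Let $W$ be the union of the $W_I$. Define
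$$S_I=W_I\cdot\frac{\ell}{3}\ \cup\ W_I\cdot\frac{f_1}{2},\qquad S=\bigcup_IS_I,\qquad\EE=W\cdot e_1 .$$
The set $S$ lies in $\overline C\cap\{\kappa=1\}$. The elements of $\EE$ are called {\it exceptional classes}.

Let $\widehat W$ be the group generated by $W$ and by all permutations of the vectors $e_p$. These permutations normalize $W$, so $\widehat W$ preserves $S$ and $\EE$. As observed in~\cite{bc}, $\bir$ acts through $\widehat W$. Indeed, by the Noether--Castelnuovo theorem it is generated by ${\rm PGL}_3({\bf k})$ and the standard quadratic involution. The first acts by permutations. The second acts by a reflection $r_0$ composed with a permutation.

The {\it chamber} of $V_I$ is the set of vectors $c$ with $c\cdot\alpha_i\ge0$ for all $i$. For $c=\delta\ell-\sum m_ie_i$ this means
$$m_1\ge\cdots\ge m_n,\qquad\delta\ge m_1+m_2+m_3 .$$
It contains $\ell$, $f_1$ and $e_n$. Let $W_c$ be the group generated by the $r_i$ with $c\cdot\alpha_i=0$. The next lemma is standard.

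\begin{lemma}\label{chamber}
If $c$ and $x$ are in the chamber and $w\in W_I$, then $c\cdot wx\ge c\cdot x$. Equality holds if and only if $wx\in W_cx$.
\end{lemma}

\proof We use induction on the length of $w$. Write $w=r_iw'$ with $w'$ shorter. Then $w'^{-1}\alpha_i$ is a nonnegative combination of simple roots~\cite[\S5.4]{humphreys}. So $wx=w'x+b\alpha_i$ with $b=x\cdot w'^{-1}\alpha_i\ge0$, and $c\cdot wx\ge c\cdot w'x\ge c\cdot x$. If equality holds, then $w'x\in W_cx$, and either $b=0$ or $r_i\in W_c$. The converse is clear, since $W_c$ fixes $c$.\qed

\subsection{The cells}

The set $S_I$ lies in $\overline C$ and in the lattice $\frac16Z\cap V_I$, so it satisfies (F). Let $\mu_I$, $F_I$, $D_I$ and $d_I$ be the objects attached to it in section~\ref{hulls}.

Put $P_0=\{\ell/3\}$. For $1\le j\le8$, let $W_j$ be generated by $r_1,\ldots,r_{j-1}$, together with $r_0$ if $j\ge3$, and put
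$$P_j={\rm conv}\big(W_j\cdot\{\ell/3,\ f_1/2\}\big)\subset V_j .$$

\begin{prop}\label{cells}
The cells of $D_I$ are the images under $W_I$ of the polytopes
$$P_0,\ \ldots,\ P_8,\qquad\{f_1/2\},\qquad[f_1/2,f_2/2].$$
For every $c\in C\cap V_I$, the vector $c-\mu_I(c)k_n$ is a nonnegative combination of exceptional classes.
\end{prop}

\proof By (F), the orbit of $c$ contains a vector of least degree. After a permutation this vector is in the chamber, for otherwise $r_0$ would lower its degree. Since $W_I$ fixes $k_n$, we may assume that $c=\delta\ell-\sum m_ie_i$ is in the chamber. By Lemma~\ref{chamber},
$$t:=\mu_I(c)=\min\Big(\frac\delta3,\ \frac{\delta-m_1}2\Big),$$
and $F_I(c)$ is the convex hull of the $W_c$-orbits of those of $\ell/3$, $f_1/2$ which attain this minimum. There are three cases.

{\it Case $m_1<\delta/3$.} Only $\ell/3$ attains the minimum, and $c\cdot\alpha_0>0$. So $W_c$ fixes $\ell$, and $F_I(c)=P_0$.

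{\it Case $m_1=\cdots=m_j=\delta/3$, with $j\ge1$ maximal.} We have $0<c^2\le\delta^2(1-j/9)$, hence $j\le8$. The group $W_c$ is generated by $W_j$ and by reflections which fix $V_j$ pointwise. So $F_I(c)=P_j$.

{\it Case $m_1>\delta/3$.} Only $f_1/2$ attains the minimum. If $m_1>m_2$, then $W_c$ fixes $f_1$, and $F_I(c)=\{f_1/2\}$. If $m_1=m_2$, then $m_3\le\delta-2m_1<m_2$, so $r_2$ is not a generator of $W_c$. The generator $r_1$ exchanges $f_1$ and $f_2$, and the other generators fix both. So $F_I(c)=[f_1/2,f_2/2]$.

All the listed polytopes occur: take $c=k_j$, $c=2\ell-e_1$ and $c=2\ell-e_1-e_2$.

In the first two cases $c-tk_n=\sum_i(t-m_i)e_i$, and the coefficients are nonnegative. In the third,
$$c-tk_n=(m_1-t)(\ell-e_1-e_2)+(m_1-m_2)e_2+\sum_{i\ge3}(t-m_i)e_i .$$
Here $m_1>t$, and $m_i\le(m_2+m_3)/2\le t$ for $i\ge3$. Also $\ell-e_1-e_2=r_0(e_3)$ is exceptional.\qed

The list does not depend on $I$. So $D_I$ is a subcomplex of $D_{I'}$ whenever $I\subset I'$.

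\begin{defi}
The complex $\DD$ is the union of the complexes $D_I$.
\end{defi}

The group $\widehat W$, and hence $\bir$, permutes the cells isometrically. The action of $\bir$ is faithful, because the vertices span $Z\otimes\R$. Each polytope of the list is contained in $P_8$, so it is a face of $P_8$.

\begin{prop}\label{cat}
The complex $\DD$ is a complete ${\rm CAT}(0)$ space, and $d(x,y)\le\|x-y\|$.
\end{prop}

\proof A polygonal path uses finitely many cells, so $d$ is the decreasing limit of the $d_I$. Hence $d$ satisfies both inequalities of Proposition~\ref{hull}. In particular $\DD$ is connected. A connected Euclidean polyhedral complex with finitely many shapes of cells is a complete geodesic metric space, whose geodesic segments are polygonal paths~\cite[Chapter I.7]{bh}. The theorem of Berg and Nikolaev concludes.\qed

We record the properties of exceptional classes that will be needed.

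\begin{lemma}\label{exceptional}
\begin{enumerate}
\item If $x\in\DD$ and $e\in\EE$, then $x\cdot e\ge0$.
\item If $Y$ is a model and $q\in B(Y)$, then $e_q\in\EE$.
\item The classes in $\EE$, $W\ell$ and $Wf_1$ are effective. Those in $Wf_1$ have at least two independent sections.
\end{enumerate}
\end{lemma}

\proof For (1) we may assume that $e=e_n$ and $x\in S_I$, and we apply Lemma~\ref{chamber} with $c=e_n$.

For (2), the surface $Y$ dominates $\PP^2$ or a Hirzebruch surface, so we may assume that it is one of these. Then $Y$ is covered by copies of the affine plane. So some birational map $Y\dashrightarrow\PP^2$ is a local isomorphism at the point below $q$. Hence $e_q=g(e_p)$ for some $g\in\bir$ and $p\in B$.

For (3), let $v$ be one of these classes, on a blow-up $X$ of $\PP^2$. We have $v\cdot\ell\ge0$, so $h^0(K_X-v)=0$. Riemann--Roch gives $h^0(v)\ge1+(v^2+\kappa(v))/2$. This bound is $1$, $3$ and $2$ respectively.\qed

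\subsection{Geodesics}

The geodesics of $\DD$ are polygonal lines in $Z\otimes\R$. We now show that they always bend towards $\overline C$.

\begin{prop}\label{bend}
Let $x$ be an interior point of a unit speed geodesic of $\DD$. Let $u$ and $v$ be the velocities just before and just after $x$, and put $w=v-u$. Then $w\in\overline C$, and $w\cdot y\ge w\cdot x$ for all $y\in\DD$.
\end{prop}

\proof Put $x_-=x-\varepsilon u$ and $x_+=x+\varepsilon v$, with $\varepsilon$ small. Then $2\varepsilon=d(x_-,x_+)\le\varepsilon\|u+v\|$. Since $\|u+v\|^2+\|v-u\|^2=4$, we get $w^2\ge0$. Choose $I$ with $x,x_\pm\in D_I$, and $c$ with $x\in F_I(c)$. Then $c\cdot x_\pm\ge c\cdot x$, so $c\cdot w\ge0$. Hence $w\in\overline C$.

Two vectors of $\overline C$ have nonnegative product. So for every $a\in\overline C$, the function $y\mapsto a\cdot y$ is convex along every geodesic. This applies to $a=w$. To finish, it is therefore enough to prove that $w\cdot\xi\ge0$ when $\xi$ is the initial unit velocity of a geodesic issuing from $x$.

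Put $z=x+\varepsilon\xi$, taking $\varepsilon$ smaller if necessary. The point $x$ is the midpoint of $x_-$ and $x_+$. The ${\rm CAT}(0)$ inequality and Proposition~\ref{cat} give
$$\varepsilon^2=d(z,x)^2\le\tfrac12\|z-x_+\|^2+\tfrac12\|z-x_-\|^2-\varepsilon^2=\varepsilon^2(1+w\cdot\xi).$$
Thus $w\cdot\xi\ge0$.\qed

The first two items of Theorem~\ref{convex} are now proved.

\subsection{Flats}

The orthogonal complement of $k_8$ in $Z\cap V_8$, with the form $\|\cdot\|^2$, is the lattice $E_8$, and $W_8$ is its Weyl group. The vertices of the Voronoi cell of $E_8$ form two orbits under this group~\cite[Chapter 4, \S8.1]{cs}. One consists of the halves of the vectors of squared norm $4$. The other consists of the thirds of the primitive vectors of squared norm $8$. Now $f_1-2k_8$ and $\ell-3k_8$ are vectors of these two kinds. Hence $P_8-k_8$ is the Voronoi cell of $E_8$, and $\dim\DD=8$.

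Put $h=k_9$, so that $h^2=0$, and let $A=\{x\in V_9:h\cdot x=1\}$. The form $\|\cdot\|^2$ makes $A/\R h$ a Euclidean affine space of dimension $8$.

\begin{prop}\label{flat}
The set $E=\DD\cap V_9$ is convex. The projection $E\to A/\R h$ is a bijective isometry, which maps the $8$-cells of $E$ to the tiles of the Voronoi tiling of $E_8$.
\end{prop}

\proof For $x\in\DD$ we have
$$h\cdot x=\kappa(x)+\sum_{p\notin\{1,\ldots,9\}}x\cdot e_p\ \ge\ 1,$$
with equality exactly on $E$, by Lemma~\ref{exceptional}(1). So $E$ is the minimum set of a convex function, and is convex.

The projection preserves $\|x-y\|$. It is injective, since $\|x-y\|^2>0$ for distinct points of $\DD$. We have $d(x,y)\le\|x-y\|$. Conversely, the geodesic $[x,y]$ lies in $E$ and projects to a path of the same length. So $d(x,y)=\|x-y\|$ on $E$.

Since $h\cdot e_9=1$, we may identify $A/\R h$ with $A\cap V_8=k_8+E_8\otimes\R$. The reflection $r_8$ acts on this space. Its mirror is the set of points $k_8+v$ with $1+v\cdot(e_8-k_8)=0$. This is the bisector of $0$ and the root $e_8-k_8$. So $W_8$ and $r_8$ generate the affine Weyl group of $E_8$, and the images of $P_8$ under this group tile $A/\R h$. They lie in $E$, so the projection is onto.\qed

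\begin{exam}\label{halphen}{\rm
Reducible cubics have codimension $2$, so a general pencil of cubics has only irreducible members. Let $X$ be the blow-up of its nine base points, so that $\Pic(X)\otimes\R=V_9$. The surface $X$ is an elliptic fibration with fibre class $h$, and we take $e_9$ as zero section.

As all fibres are irreducible, the group $\Lambda$ of sections is $\Pic^0$ of the generic fibre, namely $h^\perp/\Z h\simeq\Z^8$. It acts on $X$ by fibrewise translations, which are trivial on $h^\perp/\Z h$. So it preserves $E$ and acts on it by translations. The section $\sigma$ moves $e_9\in A$ by the vector $\sigma-e_9$, which is nonzero modulo $h$ if $\sigma\ne e_9$. Hence every nontrivial element of $\Lambda$ has an axis in $E$, and fixes no point of $\DD$.}
\end{exam}

\section{Nef classes}\label{nef}

Here we prove the third item of Theorem~\ref{convex}. By Lemma~\ref{exceptional}(3), every $x\in\DD$ is the class of an effective real divisor. It therefore has a Zariski decomposition
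$$x=P+N .$$
The class $P$ is nef. The divisor $N$ is effective, and its components are orthogonal to $P$ and have a negative definite intersection matrix. (See~\cite{bauer}; the proof there works with real coefficients and in any characteristic.) If $x$ is not nef, then $P^2=x^2-N^2>x^2\ge0$.

We shall use the following construction twice. Let $P$ be a nef class with $P^2>0$. Starting from a model which carries $P$, contract $(-1)$-curves orthogonal to $P$ for as long as possible. The result is a model $Y_P$ which still carries $P$. A curve of $Y_P$ orthogonal to $P$ has negative square, and is not a $(-1)$-curve. So it has $\kappa\le0$, by adjunction. Thus:
\begin{equation}\label{kappa}
\kappa\le0\ \mbox{ on every effective divisor of $Y_P$ orthogonal to $P$.}
\end{equation}

\subsection{Convexity}

\begin{lemma}\label{key}
In the situation of Proposition~\ref{bend}, suppose that $x=P+N$ is not nef. Then $w\cdot N\le0$.
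\end{lemma}

\proof Choose a blow-up $X$ with $\Pic(X)\otimes\R=V_I$ such that the geodesic lies in $D_I$, and build $Y_P$ from $X$. Write $N=N'+\sum a_qe_q$, where $N'$ is the push-forward of $N$ to $Y_P$ and $q\in B(Y_P)$. Since $P\cdot e_q=0$, Lemma~\ref{exceptional} gives $a_q=-N\cdot e_q=-x\cdot e_q\le0$. With~(\ref{kappa}) we obtain
$$\kappa(N)=\kappa(N')+\sum a_q\le0 .$$

Choose $c$ with $x\in F_I(c)$, and put $c'=w+\varepsilon c$ with $\varepsilon>0$. By Proposition~\ref{bend}, $c'\in C$ and $x\in F_I(c')$. By Proposition~\ref{cells},
$$c'=\mu_I(c')\,k_n+\sum_ib_i\,\epsilon_i,\qquad b_i>0,\quad\epsilon_i\in\EE .$$
We have $c'\cdot x=\mu_I(c')$ and $k_n\cdot x=1$. As $\epsilon_i\cdot x\ge0$, this forces $\epsilon_i\cdot x=0$ for all $i$. The classes $\epsilon_i$ are effective, so $\epsilon_i\cdot N=-\epsilon_i\cdot P\le0$. Since $\mu_I(c')>0$, we get $c'\cdot N\le\mu_I(c')\kappa(N)\le0$. Now let $\varepsilon\to0$.\qed

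\begin{prop}\label{nefconvex}
The set $\NN$ is convex and closed.
\end{prop}

\proof Let $\gamma$ be a geodesic with nef endpoints. Choose $X$ with $\Pic(X)\otimes\R=V_I$ and $\gamma\subset D_I$. For $y\in D_I$ put
$$\nu(y)=\big(\inf\{y\cdot a:\ a\in V_I\mbox{ nef},\ a^2=1\}\big)^2-y^2 .$$
This function is upper semicontinuous for the topology of $V_I$. If $y=P+N$ is the Zariski decomposition, the infimum is $\sqrt{P^2}$. Indeed $y\cdot a\ge P\cdot a\ge\sqrt{P^2}$, with equality for $a$ proportional to $P$ when $P^2>0$. When $P^2=0$ the class $y$ is nef, and one lets $a$ tend to its ray. Hence $\nu(y)=-N^2$, which is positive exactly when $y$ is not nef.

Suppose that $\nu$ is positive somewhere on $\gamma$. Let $x=P+N$ be the last point of $\gamma$ at which $\nu$ is maximal. It is an interior point. For $y\in\gamma$ near $x$, the class $y-N$ is near $P$, hence in $C$. So $y\cdot a\ge(y-N)\cdot a\ge|y-N|$ for every nef $a$ with $a^2=1$. Therefore
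$$\nu(y)\ \ge\ N^2-2\,y\cdot N ,$$
with equality at $y=x$. Let $u$ and $v$ be the velocities before and after $x$. Maximality gives $u\cdot N\le0$. Since $x$ is the last maximum, $v\cdot N>0$. Thus $(v-u)\cdot N>0$, which contradicts Lemma~\ref{key}. So $\NN$ is convex.

Now let $x=P+N$ be a point of $\DD$ which is not nef. Since $\DD$ has finitely many shapes, there is $\varepsilon>0$ with the following property~\cite[Chapter I.7]{bh}. Every $y$ with $d(x,y)<\varepsilon$ can be written $y=(1-\lambda)x+\lambda z$, where $z$ lies in a cell containing $x$ and $0\le\lambda\le d(x,y)/\varepsilon$. By Proposition~\ref{cells}, $z\cdot x$ is at most a universal constant $R$. If $y$ is nef, then
$$(1-\lambda)P^2\ \le\ y\cdot P\ \le\ y\cdot x\ \le\ (1-\lambda)x^2+\lambda R .$$
Since $P^2>x^2$, this is impossible for small $\lambda$. So $\NN$ is closed.\qed

\subsection{The surface attached to a nef point}

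\begin{prop}\label{surface}
Let $x\in\NN$, and let $G$ be its stabilizer in $\bir$.
\begin{enumerate}
\item If $x^2>0$, then $x$ is carried by a model $Y$ with $K_Y^2>0$ on which $G$ acts by automorphisms.
\item If $x^2=0$, then $2x$ is the fibre class of a Hirzebruch model, and $G$ is conjugate to $J$.
\end{enumerate}
\end{prop}

\proof (1) Take $Y=Y_x$. We claim that the exceptional classes orthogonal to $x$ are exactly the $e_q$ with $q\in B(Y)$. Let $e$ be such a class, and write $e=e'+\sum a_qe_q$ with $e'\in\Pic(Y)$. The form is negative definite on $x^\perp$, and $e^2=-1$. So either $e=\pm e_q$ for some $q$, or $e=e'$. In the first case the sign is $+$, since $\kappa(e)=1$. In the second, $e$ is an effective class on $Y$, orthogonal to $x$, with $\kappa(e)=1$. This contradicts~(\ref{kappa}). Together with Lemma~\ref{exceptional}(2), this proves the claim.

It follows that $G$ preserves the set of the $e_q$, and hence its orthogonal complement $\Pic(Y)$. So the elements of $G$ have no base point on $Y$, and are automorphisms.

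The point $x$ lies in $wP_8\subset wV_8$ for some $w\in W$. The classes $we_p$ with $p\notin\{1,\ldots,8\}$ are exceptional and orthogonal to $x$. By the claim they are orthogonal to $\Pic(Y)$. So $\Pic(Y)\subset wV_8$. Its rank $\rho$ is at most $9$, and $K_Y^2=10-\rho>0$.

(2) An isotropic vector spans an extremal ray of $\overline C$, and $\kappa=1$ on $\DD$. So $x$ is a vertex $f/2$, with $f\in Wf_1$. By Lemma~\ref{exceptional}(3), on a model $X$ carrying $f$ the system $|f|$ has a nonzero moving part $M$. As $f$ is nef and $f^2=0$, we have $f\cdot M=0$. By the Hodge index theorem $M$ is proportional to $f$, so $M^2=0$.

Hence $|M|$ has no base point, and defines a fibration $X\to\PP^1$ with connected fibres. Its general fibre $\phi$ is integral, and its class is a positive multiple of $f$. Thus $K_X\cdot\phi<0$. By adjunction $\phi$ is a smooth rational curve with $\kappa(\phi)=2$, so its class is $f$. Contracting $(-1)$-curves in the fibres leads to a Hirzebruch surface. The group $G$ is the stabilizer of its ruling, which is birationally equivalent to a pencil of lines.\qed

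\noindent{\it End of the proof of Theorem~\ref{convex}.} By Propositions~\ref{nefconvex} and~\ref{surface}, one inclusion remains to be proved. Let $Y$ be a model with $K_Y^2>0$, and let $x$ be a nef class on $Y$ with $\kappa(x)=1$. Choose a blow-up $X$ of $\PP^2$ which dominates $Y$, with $\Pic(X)\otimes\R=V_I$.

The class $x$ is nonnegative on exceptional classes, because they are effective. So the last assertion of Proposition~\ref{cells} gives $b\cdot x\ge\mu_I(b)$ for all $b\in C\cap V_I$.

Put $c=-K_Y$. We have $c^2>0$ and $c\cdot x=1$, so $c\in C$. Also $c=k_n+\sum e_q$, where $q$ runs over the points blown up by $X\to Y$. By Lemma~\ref{exceptional}, $c\cdot s\ge1$ for all $s\in S_I$. Hence $\mu_I(c)\ge1=c\cdot x\ge\mu_I(c)$. Lemma~\ref{elementary}(1), with $t=0$, shows that $x\in F_I(c)$.\qed

\section{Fixed points and translation lengths}

Let $o=\ell/3$. For $g\in\bir$ we have $g(\ell)\cdot\ell=\deg g$. So Proposition~\ref{cat} gives
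\begin{equation}\label{orbit}
d(o,go)^2\ \le\ \|go-o\|^2=\tfrac29(\deg g-1).
\end{equation}

\noindent{\it Proof of Theorem~\ref{complex}.} The complex is complete and ${\rm CAT}(0)$ by Proposition~\ref{cat}. The first item follows from Propositions~\ref{cells} and~\ref{flat}, since $W$ is transitive on $8$-cells.

We turn to the second item. A bounded group has bounded orbits by~(\ref{orbit}), so it fixes a point~\cite[Corollary II.2.8]{bh}. The stabilizer of the pencil of lines through $p$ fixes the vertex $(\ell-e_p)/2$. So every group of Mori type fixes a point.

Conversely, let $G$ fix a point of $\DD$. The set $\NN$ is closed, convex and invariant. So $G$ also fixes the nearest point $x$ of $\NN$. If $x^2=0$, then $G$ is conjugate into $J$ by Proposition~\ref{surface}. If $x^2>0$, then $G$ fixes the point $x/|x|$ of the hyperbolic space. Writing $r$ for the hyperbolic distance from this point to $\ell$, we get $\deg g\le\cosh(2r)$ for all $g\in G$. So $G$ is bounded. Finally, $\bir$ has no fixed point by Example~\ref{halphen}.

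The third item is a theorem of Bridson~\cite{bridson}. On a connected Euclidean polyhedral complex with finitely many shapes, every cellular isometry attains its minimal displacement, and these minima form a discrete set. In a ${\rm CAT}(0)$ space, an isometry which attains a positive minimal displacement has an axis~\cite[Theorem II.6.8]{bh}.\qed

\begin{rem}{\rm
With Proposition~\ref{surface}, this proof shows that a group of Mori type either preserves a ruling or acts by automorphisms on a model with $K_Y^2>0$. For finite and for algebraic groups, this is a form of the classical dichotomy between conic bundles and del Pezzo surfaces. Here it follows from the existence of circumcenters.}
\end{rem}

\noindent{\it Proof of Corollary~\ref{optimal}.} The first assertion follows from Theorem~\ref{complex}. For the second, consider the group $\Lambda\simeq\Z^8$ of Example~\ref{halphen}. Its nontrivial elements fix no point of $\DD$, so they lie in no group of Mori type. Hence $\Lambda$ acts freely on the given contractible complex. The dimension of that complex is therefore at least the cohomological dimension of $\Z^8$, which is $8$.\qed

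\noindent{\it Proof of Corollary~\ref{degree}.} We have $d(o,g^no)\ge|n|\,\tau(g)$, and the inequality follows from~(\ref{orbit}). An element $g\in\Lambda$ acts by a translation on the flat $E$, which contains $o$. By Proposition~\ref{flat}, $|n|\,\tau(g)=d(o,g^no)=\|g^no-o\|$, so equality holds.\qed

\end{document}
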